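\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\Aff}{\mathbb A}
\newcommand{\GG}{\mathbb G}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\sA}{\mathscr A}
\newcommand{\sU}{\mathscr U}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fP}{\mathfrak P}
\newcommand{\Ms}{\overline M}
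\newcommand{\gh}{\overline{\mathcal M}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator*{\colim}{colim}

\title[The Log Quantum $K$-ring]{The Log Quantum $K$-ring and Log Quantum Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every smooth projective variety with a simple normal crossings divisor, we construct a log quantum $K$-ring and a log quantum cohomology ring. Both are commutative, associative and unital, with no positivity hypothesis. They belong to a system of operations in all genera satisfying splitting and forgetting axioms, and the whole system is canonically invariant under log blowups. We compute the rings of toric varieties.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The Gromov--Witten invariants of a smooth projective variety are the structure constants of a ring. This paper constructs such a ring for log Gromov--Witten invariants, in $K$-theory and in cohomology. Our starting point is the theory of log virtual structure sheaves of Chou, Herr and Lee \cite{CHL}, in particular their pushforward theorem.

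Let $X$ be a smooth projective complex variety and $D=D_1+\dots+D_m$ a simple normal crossings divisor. For a contact order $s\in\ZZ^m$, let $Y_s$ be the total space of the normal bundle of $D_s:=\bigcap_{s_j\ne0}D_j$, with fiber coordinates $y_j$. Its log structure comes from the coordinate hyperplanes and the remaining $D_j$. Put
\[
Z_s:=\{y_j=0\text{ for all $j$ with }s_j<0\}\subseteq Y_s .
\]
Write $h^\circ(Y,Z)$ for either the Grothendieck group of perfect complexes on $Y$ supported on $Z$, or for $H^*_Z(Y,\QQ)$. The \emph{state space} is
\[
\HH(X):=\bigoplus_{s\in\ZZ^m}\HH_s,\qquad \HH_s:=\colim_{Y'\to Y_s}h^\circ(Y',Z').
\]
The colimit runs over smooth log alterations (log blowups and root stacks), and $Z'$ is the preimage of $Z_s$. Since $Y_0=Z_0=X$, there is a class $1\in\HH_0$. For each effective curve class $\beta$ and $2g-1+n>0$, Definition~\ref{def:Omega} gives an $S_n$-equivariant operation
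\[
\Omega_{g,n,\beta}:h^\circ(\Ms_{g,n+1})\otimes\HH(X)^{\otimes n}\longrightarrow\HH(X)
\]
by counting log curves with $n$ inputs and one output. Set $\Omega_{g,n}=\sum_\beta Q^\beta\Omega_{g,n,\beta}$.

\begin{theorem}[$=$\ref{thm:axioms}]\label{thm:A}
The following hold in $K$-theory and in cohomology.
\begin{enumerate}
\item (Splitting) If $\gl:\Ms_{g_1,k+1}\times\Ms_{g_2,n-k+2}\to\Ms_{g,n+1}$ joins the output of the first curve to the first input of the second, then
\[
\Omega_{g,n}(\gl_*(\xi_1\boxtimes\xi_2);a_1,\dots,a_n)
=\Omega_{g_2,n-k+1}\big(\xi_2;\Omega_{g_1,k}(\xi_1;a_1,\dots,a_k),a_{k+1},\dots,a_n\big).
\]
\item (Forgetting) If $\pi$ forgets the last input, then
\[
\Omega_{g,n+1}(\xi;a_1,\dots,a_n,1)=\Omega_{g,n}(\pi_*\xi;a_1,\dots,a_n).
\]
\item (Unit) $\Omega_{0,2}(1;a,1)=a$.
\item (Duality) In cohomology, the pairing $(a,b)=\int_{Y'}ab$ between $\HH_s$ and $\HH_{-s}$ is nondegenerate, and $(\Omega_{g,n}(\xi;a_1,\dots,a_n),a_0)$ is $S_{n+1}$-equivariant.
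\end{enumerate}
\end{theorem}

The three boundary points of $\Ms_{0,4}\cong\mathbb P^1$ have the same class, so we obtain:

\begin{corollary}\label{cor:ring}
The product $a*b:=\Omega_{0,2}(1;a,b)$ makes $\HH(X)[[Q]]$ a commutative, associative ring with unit $1$. In $K$-theory it is defined over $\ZZ$. In cohomology it is a graded-commutative Frobenius algebra.
\end{corollary}

We call these rings the \emph{log quantum $K$-ring} and the \emph{log quantum cohomology} of $(X,D)$. The usual log Gromov--Witten invariants occur among the matrix coefficients of the operations (Remark~\ref{rmk:compare}).

A smooth projective subdivision $\Sigma$ of $\RR^m_{\ge0}$ defines a log blowup $p:X_\Sigma\to X$, which is again a simple normal crossings pair. Iterated blowups of intersections of boundary divisors are examples. The pair $X_\Sigma$ has different strata and different contact orders from $X$. Its theory is nevertheless the same.

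\begin{theorem}[$=$\ref{thm:invariance}]\label{thm:B}
There is a canonical isomorphism $\Phi:\HH(X)\to\HH(X_\Sigma)$ with $\Phi(1)=1$ and
\[
\Phi\big(\Omega^X_{g,n,\beta}(\xi;a_1,\dots,a_n)\big)=\sum_{p_*\beta'=\beta}\Omega^{X_\Sigma}_{g,n,\beta'}(\xi;\Phi a_1,\dots,\Phi a_n).
\]
The sum is finite. In cohomology, $\Phi$ preserves the pairing.
\end{theorem}

For a toric variety with its full boundary, the ring at $Q=1$ is the group ring of the cocharacter lattice over $\HH_0$ (Proposition~\ref{prop:toric}).

\medskip

The quantum $K$-ring without log structure is due to A.~Givental \cite{Giv} and Y.-P.~Lee \cite{Lee}. M.~Gross and B.~Siebert proposed a log quantum cohomology ring in \cite{GS18}. They constructed a degree-zero ring when $\pm(K_X+D)$ is nef or the pair is log Calabi--Yau \cite{GS19}, using the punctured maps of \cite{ACGS}; see \cite{Joh24,Bud} for other approaches to that ring. H.~Fan, L.~Wu and F.~You constructed a relative quantum cohomology ring for smooth $D$ \cite{FWY}. H.-H.~Tseng and You treated normal crossings divisors by means of root stacks \cite{TY}, and we index the state space as they do. Their invariants differ from the log invariants and change under log blowups. The refined punctured invariants of \cite{BNR} also change; see \cite{Joh26} for the behavior of punctured invariants under log blowups.

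The closest earlier work is that of L.~Herr, D.~Holmes and P.~Spelier \cite{HHS}. They use \emph{pierced} curves \cite{HS}, whose tropical legs have finite length, to define birationally invariant virtual classes in log Chow groups. They prove a gluing formula which holds after multiplication by piecewise linear functions that may be nilpotent. For separating nodes they remove this factor on an auxiliary alteration of the target. We take the idea of finite legs from these papers; it is also implicit in the point constraint of \cite{GS19}. Our contribution is a single state space closed under all the operations, with its unit, its duality and the isomorphism $\Phi$, together with the entire $K$-theoretic version.

Three ingredients make this work.
\begin{itemize}
\item The end of a leg is evaluated in the normal bundle $Y_s$, and insertions are supported on $Z_s$. The virtual class is then cut out by the leg lengths alone, and it glues with no correction factor (Section~\ref{s:gluing}).
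\item An output lies a priori in an \emph{inverse limit} over alterations, like the group $K_\dagger$ of \cite{CHL}, whereas an input must lie in the \emph{colimit}. Section~\ref{s:push} uses weak semistable reduction to show that outputs lie in the colimit. Related arguments appear in \cite{MR,ACH,DHK}.
\item A node of a curve in $X$ can be cut using the contact orders of any $X_\Sigma$. Cutting one node in two ways proves Theorem~\ref{thm:B} (Section~\ref{s:invariance}).
\end{itemize}

The state space has infinite rank in general, so we do not formulate the loop axiom as a trace; in cohomology the result is a partial cohomological field theory. We make no claim about a K\"unneth theorem or a comparison with symplectic cohomology.

\subsection{Conventions and Definitions}

We work over $\mathbb C$ with fs log structures, and $\times^\ell$ is the fs fiber product. The $D_j$ are smooth, but may be empty or disconnected. Algebraic stacks are tacitly replaced by quasicompact open substacks containing the images of the moduli spaces at hand.

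A section $\varphi$ of $\gh^{gp}$ determines a line bundle $\OO(\varphi)$. We write $\varphi\ge0$ if $\varphi$ lies in the characteristic monoid $\gh$. Then $\OO(\varphi)$ has a canonical section, with zero locus $V(\varphi)$. A \emph{tropical point} is a geometric point together with a homomorphism $\gh\to\RR_{\ge0}$.

Write $h_\circ$ for the Grothendieck group of coherent sheaves or for rational Borel--Moore homology. On a smooth Deligne--Mumford stack, $h^\circ(Y,Z)=h_\circ(Z)$. The symbol $[\,\cdot\,]$ denotes a (virtual) structure sheaf or fundamental class. We use the functoriality of virtual pullbacks, and their commutation with proper pushforwards, flat pullbacks and Gysin maps \cite{Man,Qu,BS,Kha}.

The two theories are treated at once. \emph{In cohomology, every line bundle that appears as a factor in a formula is to be replaced by $1$.} Identities between virtual classes are then proved in rational Chow groups and carried to homology by the cycle map. Koszul signs are suppressed.

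\section{Pushforward in Log $K$-theory}\label{s:push}

An \emph{alteration} of a log smooth stack is obtained by subdividing its cones and passing to sublattices of finite index, compatibly with faces. It is proper, birational and of DM type, and it is a monomorphism of fs log stacks. Alterations are stable under fs pullback. Any finite set of continuous rational piecewise linear functions on the cones becomes a set of sections of $\gh^{gp}$ on some alteration.

We use the following form of Hironaka's theorem.

\begin{theorem}[{\cite[Proposition 2.3]{CHL}}]\label{thm:hironaka}
If $q:\fA'\to\fA$ is a proper birational morphism of DM type between log smooth algebraic stacks, then $Rq_*\OO_{\fA'}=\OO_\fA$.
\end{theorem}

\begin{definition}
A \emph{model} is a morphism $M\to\fA$ from a separated DM stack of finite type to a log smooth algebraic stack, with an operator $\theta$ from $\fA$ to $M$ that is a composite of refined Gysin maps and virtual pullbacks. For an alteration $\fA'\to\fA$, put
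\[
M':=M\times_\fA\fA',\qquad [M']:=\theta[\fA']\in h_\circ(M').
\]
\end{definition}

By Theorem~\ref{thm:hironaka}, these classes are compatible under pushforward. They define $[M]\in h_\dagger(M):=\lim h_\circ(M')$. They depend only on a neighborhood of the image of $M$ in $\fA$.

Let $\sU$ be the Artin fan of a smooth fan and $Y\to\sU$ a strict smooth map from a variety. For $Z\subseteq Y$ closed, put $h^\dagger(Y,Z):=\colim h^\circ(Y',Z')$, where $Y'=Y\times_\sU\sU'$ and $\sU'$ runs over the smooth alterations of $\sU$. A \emph{map} from a model to $Y$ is a morphism $M\to Y$ lying over a log morphism $\fA\to\sU$.

Two models mapping to $Y$ have a fiber product $M_1\times^\ell_YM_2$. It is the model over the log smooth stack $\fA_1\times^\ell_\sU\fA_2$ obtained by pulling back $M_1\times M_2$ and then the relative diagonal $\Delta_{Y/\sU}:Y\to Y\times_\sU Y$. Its operator is $\Delta_{Y/\sU}^!\theta_1\theta_2$.

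\begin{proposition}\label{prop:push}
Let $f:M\to Y$ be a map from a model. Let $S\subseteq M$ be closed and proper over $Y$, with $f(S)\subseteq Z$. Let $\alpha$ be a class in $h^\circ$ of some alteration of $M$, supported over $S$. There is a unique class $f_!\alpha\in h^\dagger(Y,Z)$ such that, for every map $e:N\to Y$ from a model,
\begin{equation}\label{eq:basechange}
e^*(f_!\alpha)\cap[N]=\mathrm{pr}_{N*}\big(\alpha\cap[M\times^\ell_YN]\big)\quad\in h_\dagger(e^{-1}Z).
\end{equation}
On every sufficiently fine $Y'$ it is represented by $f_*(\alpha\cap[M'])$.
\end{proposition}

\begin{proof}
Replace $\fA$ by an alteration on which $\alpha$ is defined. Choose a smooth subdivision of the fan of $\sU$ in which the image of every cone of $\fA$ is a union of cones, and then take sufficiently divisible roots along its rays. This gives a smooth alteration $\sU'$ for which $\fA':=\fA\times^\ell_\sU\sU'\to\sU'$ is integral and saturated \cite[\S\S4--5]{AK}, \cite{Mol}. Being log smooth, this map is flat, and its fs base changes are ordinary base changes. Put
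\[
\gamma:=f_*(\alpha\cap[M'])\in h_\circ(Z')=h^\circ(Y',Z').
\]

Let $N\to\fB$ be a model mapping to $Y$, and let $\fB'$ be any alteration of $\fB$ that maps to $\sU'$. Since $Y'$ is smooth,
\[
e^*\gamma\cap[N']=\Delta_{Y'}^!(\gamma\times[N'])=\mathrm{pr}_{N'*}\big(\alpha\cap\Delta^!_{Y'}([M']\times[N'])\big).
\]
The diagonal of $Y'$ is the composite of $\Delta_{Y'/\sU'}$ with a smooth base change of $\Delta_{\sU'}$. Hence
\[
\Delta^!_{Y'}([M']\times[N'])=\Delta^!_{Y'/\sU'}\theta_M\theta_N\Delta_{\sU'}^![\fA'\times\fB'].
\]
Flatness gives $\Delta_{\sU'}^![\fA'\times\fB']=[\fA'\times_{\sU'}\fB']$. This fiber product equals $\fA\times^\ell_\sU\fB'$, an alteration of $\fA\times^\ell_\sU\fB$. So $\gamma$ satisfies \eqref{eq:basechange}. Taking $N=Y$ gives uniqueness and the last assertion.
\end{proof}

\section{Pierced Maps and the Operations}\label{s:maps}

The divisors $D_j$ define a smooth map $X\to\sA:=[\Aff^m/\GG_m^m]$ with relative tangent bundle $T^\ell_X=T_X(-\log D)$. Let $\Sigma$ be a smooth projective subdivision of $\RR^m_{\ge0}$, with primitive ray generators $u_\rho$. It gives an alteration $\sA_\Sigma\to\sA$ and the variety $X_\Sigma=X\times_\sA\sA_\Sigma$ with boundary divisors $D_\rho$. A point of $\RR^m_{\ge 0}$ has unique \emph{$\Sigma$-coordinates} $y_\rho\ge0$, supported on a cone, such that it equals $\sum y_\rho u_\rho$.

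To prove invariance, we allow the legs of a curve in $X$ to carry contact orders of any $X_\Sigma$.

\begin{definition}
A \emph{$\Sigma$-sector} is an integer vector $s=(s_\rho)$ whose support spans a cone $\sigma$ of $\Sigma$. Put $\bar s=\sum s_\rho u_\rho\in\ZZ^m$. Let $\sU_s\subseteq\sA_\Sigma$ be the open substack given by the cones containing $\sigma$ and their faces. Define $Z_s\subseteq Y_s$ as in the introduction, for the pair $X_\Sigma$. Then $Y_s\to\sU_s$ is strict and smooth. Put $\HH_s=h^\dagger(Y_s,Z_s)$. A sector is \emph{standard} if $\Sigma$ is the trivial subdivision.
\end{definition}

The sum of the $\HH_s$ over all $\Sigma$-sectors is $\HH(X_\Sigma)$. Note that $Y_{-s}=Y_s$ and that $Z_s\cap Z_{-s}$ is the zero section, which is proper.

Let $J$ be the smallest set with $\sigma\subseteq\RR^J$. For $y:S\to\sU_s$, let $\bar y:S\to\sA$ be the composite, a tuple of line bundles with sections. Let $\bar y^J$ be obtained by replacing the sections indexed by $J$ with zero. A lift of $y$ to the normal bundle $Y_s$ is a lift to $X_\Sigma$ of the map obtained from $y$ by setting the sections indexed by $\sigma$ to zero. Therefore
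\begin{equation}\label{eq:lifts}
S\times_{y,\sU_s}Y_s=S\times_{\bar y^J,\sA}X .
\end{equation}

Fix an integral strictly convex piecewise linear function $w$ on $\Sigma$, with values $w_\rho=w(u_\rho)$. The divisor $\sum w_\rho D_\rho$ is ample relative to $X$.

\begin{lemma}\label{lem:lines}
Along a segment in $\RR^m_{\ge0}$ with velocity $v\in\ZZ^m$, the $\Sigma$-coordinates are piecewise linear, and each slope is a $\Sigma$-sector $s$ with $\bar s=v$. An interior point of the segment has slope $s$ on a neighborhood exactly when $y_\rho>0$ there for all $\rho$ in the support of $s$. The number $\sum w_\rho s_\rho$ strictly increases whenever $s$ changes. Hence each sector occupies at most one subsegment, and the sectors occur in an order independent of the segment.
\end{lemma}

\begin{proof}
If these $y_\rho$ are positive at a point, a small motion along $\pm v=\pm\sum s_\rho u_\rho$ stays in the same cone and has slope $s$. Conversely, a nonconstant nonnegative linear function on an open interval is positive.

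The number $\sum w_\rho s_\rho$ is the slope of $w$, so it is nondecreasing. If $w$ is linear on a subsegment, strict convexity puts that subsegment in one cone, and the sector is constant on it.
\end{proof}

Let $\fM=\fM_{g,I,\beta}$ be Costello's stack of prestable curves with markings $x_i$, $i\in I$, whose components are labeled by effective classes $\beta_v$ summing to $\beta$, with every component of class zero stable \cite{Cos}. It is \'etale over the stack of prestable curves, and adding one marking gives its universal curve. Let $T_i$ be the tangent line at $x_i$. Let $\fP$ be the total space of $\bigoplus T_i$, with log structure from the boundary of $\fM$ and the coordinate hyperplanes. It is log smooth. It parametrizes log curves with \emph{leg lengths} $\ell_i\ge0$ and isomorphisms $\OO(\ell_i)\cong T_i$.

\begin{construction}\label{con:moduli}
Fix sectors $s_i$ for $i\in I$, possibly belonging to different subdivisions. Let $\fA\to\fP$ parametrize $\varphi\in\Gamma(C,\gh^{gp}_C)^m$, viewed as a piecewise linear map on the tropical curve, subject to the following conditions. Here $v_i$ is the vertex carrying leg $i$.
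\begin{enumerate}
\item[(a)] $\varphi\ge0$ at each vertex, $\varphi$ has slope $\bar s_i$ on leg $i$, and $\OO_C(\varphi_j)$ has degree $D_j\cdot\beta_v$ on the component $v$.
\item[(b)] The endpoint $\varphi(v_i)+\ell_i\bar s_i$ is $\ge0$ and lifts to a map $y_i$ to $\sU_{s_i}$.
\item[(c)] The minimum $\ell_i'$ of $\ell_i$ and the $y_{i,\rho}/s_{i,\rho}$ with $s_{i,\rho}>0$ exists in $\gh$. That is, $\ell_i-\ell'_i$ and these $y_{i,\rho}-s_{i,\rho}\ell_i'$ are $\ge0$, and at each point one of them is zero.
\end{enumerate}
Thus $\ell'_i$ is the length of the final subsegment of the leg that has sector $s_i$. For a standard sector, (c) is automatic and $\ell_i'=\ell_i$.

For a fixed graph and fixed slopes, these conditions are piecewise linear equations and inequalities. So $\fA\to\fP$ is locally pulled back from maps of Artin fans, as in \cite{AW,ACGS}. In particular $\fA$ is algebraic and log smooth, of the same dimension as $\fP$. Put $\fA^0:=V(\ell'_i:i\in I)$.

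Away from the markings, $\OO_C(\varphi_j)$ has a canonical section. It extends over $x_i$ if $\bar s_{ij}\ge0$. If $\bar s_{ij}<0$, then $\varphi_j(v_i)\ge\ell_i'$. Over $\fA^0$ the section is then zero near $x_i$, and we extend it by zero. This defines a map of underlying stacks $C\to\sA$ over $\fA^0$.

Let $M=M_{g,I,\beta}(s_I)$ parametrize the lifts $f:C\to X$ of this map with the prescribed classes $\beta_v$. The map $c:M\to\fA^0$ has the usual perfect obstruction theory, dual to $R\pi_*f^*T^\ell_X$. We make $M\to\fA$ a model by
\[
\theta:=c^!\circ0^!,
\]
where $0^!$ is the refined Gysin map for the section $(\ell'_i)$ of $\bigoplus\OO(\ell_i')$.
\end{construction}

The restriction of $C\to\sA$ to $x_i$ is $\bar y_i^J$. Indeed, the line bundles are
\[
x_i^*\OO_C(\varphi_j)=\OO(\varphi_j(v_i))\otimes T_i^{\bar s_{ij}}=\OO(\bar y_{ij}),
\]
and the sections agree for $j\notin J$. If $\bar s_{ij}\ne0$, the section vanishes at $x_i$. If $j\in J$ and $\bar s_{ij}=0$, some ray has $s_{i,\rho}>0$ and $(u_\rho)_j>0$. Then $\varphi_j(v_i)=\bar y_{ij}\ge y_{i,\rho}\ge\ell'_i$, and the section vanishes again.

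By \eqref{eq:lifts}, the point $f(x_i)$ therefore defines a map from the model,
\[
\ev_i:M\to Y_{s_i},
\]
lying over $y_i:\fA\to\sU_{s_i}$. Its image lies in $Z_{-s_i}$, because $y_{i,\rho}\ge\ell_i'$ when $s_{i,\rho}>0$.

\begin{lemma}\label{lem:proper}
The stack $M$ is Deligne--Mumford and proper over $\prod Z_{-s_i}$.
\end{lemma}

\begin{proof}
Suppose the sectors are standard. Forgetting the $\ell_i$ maps $M$ to the stack $P$ of stable punctured maps of class $\beta$ and contact orders $s_i$. Since $X$ is projective and $\gh_X$ is globally generated, $P$ is a proper DM stack \cite[\S3]{ACGS}.

Adjoining the generators $\ell_i$, with zero sections, does not change the underlying stack of $P$. Imposing (b) adjoins a coordinate $y_{ij}$ for each $s_{ij}<0$, subject to the relation $y_{ij}+|s_{ij}|\ell_i=\varphi_j(v_i)$, and then integralizes and saturates. So $M$ is finite over the vector bundle with these coordinates, which is $P\times_{\prod D_{s_i}}\prod Z_{-s_i}$.

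For general sectors, $M$ is closed in the pullback of an alteration to $M(\bar s_I)\times^\ell_{\sA^I}\prod\sU_{s_i}$. Hence it is proper over $\prod(Y_{\bar s_i}\times_\sA\sU_{s_i})$. On $Z_{-s_i}$, the sections $\bar y_{ij}$ with $j\in J$ and $\bar s_{ij}=0$ vanish, as above. So \eqref{eq:lifts} identifies $Z_{-s_i}$ with a closed substack of the $i$th factor.
\end{proof}

Assume $2g-2+|I|>0$ and let $\st:\fM\to\Ms_{g,I}$ be the stabilization. Let $\partial_i$ be the length of the path from the stabilized tropical curve to $v_i$, so that $\st^*T_i=T_i(\partial_i)$. Put
\[
\tau_i:=\OO(\ell'_i-\ell_i-\partial_i)=\OO(\ell_i')\otimes\st^*T_i^{-1}.
\]

\begin{definition}\label{def:Omega}
Let $I=\{0,\dots,n\}$ and $a_i\in\HH_{s_i}$ for $i\ge1$, with arbitrary sectors $s_i$. For a subdivision $\Sigma$, put
\[
\Omega^\Sigma_{g,n,\beta}(\xi;a_1,\dots,a_n):=\sum_r\ev_{0!}\Big(\tau_0\cdot\st^*\xi\cdot\prod_{i\ge1}\ev_i^*a_i\Big)\in\HH(X_\Sigma).
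\]
Here $r$ runs over the $\Sigma$-sectors, and its term is computed on $M_{g,I,\beta}(-r,s_1,\dots,s_n)$. We omit $\Sigma$ when it is trivial.
\end{definition}

The sum is finite, since (a) forces $\bar r=\sum\bar s_i-(D_j\cdot\beta)_j$. The class being pushed forward is supported where each $\ev_i$, $i\ge1$, lies in the proper variety $Z_{s_i}\cap Z_{-s_i}$. By Lemma~\ref{lem:proper}, this support is proper over $Z_r$. So Proposition~\ref{prop:push} applies, and the term lies in $\HH_r$. A leg with sector zero has $\ell'=\ell$, and changing its subdivision only alters $\fA$. It does not change the operations.

\begin{remark}\label{rmk:compare}
If all sectors are standard and nonnegative, (b) is automatic. Then $M$ is the stack of log stable maps of \cite{GS13} with the extra generators $\ell_i$, and $[M]$ is its usual virtual class \cite{AW,CHL}. Let the $a_i$ be pulled back from the strata $D_{s_i}$. The pairing of $\Omega_{g,n,\beta}(\xi;a_1,\dots,a_n)$ with $a_0$ is then a log Gromov--Witten invariant. In $K$-theory it is a log quantum $K$-invariant of \cite{CHL} with the descendant factor $\tau_0$.

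For $D=\varnothing$, expanding $\OO(-\partial_0)$ by inclusion--exclusion gives the alternating sum over chains of curves that defines the product of \cite{Giv,Lee}.
\end{remark}

We say an identity of virtual classes holds \emph{with insertions} if it holds after fs pullback along every alteration of $\prod_{i\in I}\sU_{s_i}$. It may then be capped with any classes $\ev_i^*a_i$. In the proofs we fix such an alteration and suppress it from the notation.

\section{The Gluing Theorem}\label{s:gluing}

Let $M=M_{g,I,\beta}(s_I)$, with arbitrary sectors, and consider a gluing map
\[
\gl:\fD=\fM_{g_1,I_1\cup\{\bullet\},\beta_1}\times\fM_{g_2,I_2\cup\{\circ\},\beta_2}\longrightarrow\fM .
\]
Choose any subdivision $\Sigma$. For each $\Sigma$-sector $r$, put
\[
N_r:=M_{g_1,I_1\cup\{\bullet\},\beta_1}(s_{I_1},-r)\times^\ell_{Y_r}M_{g_2,I_2\cup\{\circ\},\beta_2}(s_{I_2},r).
\]
Condition (a) determines $\bar r$, so only finitely many $N_r$ are nonempty.

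\begin{theorem}[``The gluing theorem'']\label{thm:gluing}
Gluing $x_\bullet$ to $x_\circ$ defines proper maps $q_r:N_r\to M\times_\fM\fD$ compatible with the $\ev_i$ for $i\in I$. With insertions,
\[
\gl^![M]=\sum_rq_{r*}\big(\OO(\ell'_\bullet-\ell_\bullet)\cap[N_r]\big).
\]
\end{theorem}

The left side does not depend on $\Sigma$. For the trivial subdivision, the right side has one term and no twist.

\begin{proof}
\textbf{Step 1: The boundary divisor.}
Let $\fN$ parametrize a pair of log curves in $\fD$ with the data of Construction~\ref{con:moduli}, except at the legs $\bullet$ and $\circ$. These have slopes $-\bar r$ and $\bar r$, but no lengths. Instead there is one $\delta\ge0$ with
\[
\OO(\delta)\cong T_\bullet\otimes T_\circ,\qquad\varphi(v_\circ)=\varphi(v_\bullet)-\delta\bar r .
\]
The stack $\fN$ is log \'etale over the total space of the normal bundle of $\gl$, so it is log smooth. Its divisor $V(\delta)$ is $\fA\times_\fM\fD$.

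On a log smooth stack, the section attached to an element of $\gh$ is a non-zero-divisor. Hence $\gl^![\fA]=[V(\delta)]$, and this is also the Gysin pullback of $[\fN]$ by $\delta$. By Theorem~\ref{thm:hironaka}, it is the pushforward of the class of $V(\delta)$ in any alteration $\fN'$ of $\fN$.

\textbf{Step 2: Subdividing the edge.}
Apply Lemma~\ref{lem:lines} to the segment from $\varphi(v_\bullet)$ to $\varphi(v_\circ)$, which has length $\delta$. Let $\delta_r$ be the length of the subsegment with sector $-r$, and let $d_r$ be the sum of the $\delta_{r'}$ over the sectors preceding it in the order of that lemma. These are continuous rational piecewise linear functions, and $\sum\delta_r=\delta$. Where $\delta_r>0$, the subsegment starts at distance $d_r$ from $v_\bullet$.

Choose $\fN'$ so that the $\delta_r$, and the $\Sigma$-coordinates of the points at distance $d_r$, are sections of $\gh$. The ideals $\OO(-d_r)$ filter $\OO_{V(\delta)}$, and the graded pieces give
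\begin{equation}\label{eq:telescope}
[V(\delta)]=\sum_r\OO(-d_r)\cap[V(\delta_r)]\qquad\text{on }\fN'.
\end{equation}

\textbf{Step 3: Identifying the terms.}
The model $N_r$ lies over $\fA_1\times^\ell_{\sU_r}\fA_2$. This stack maps to $\fN$ by $\delta=\ell_\bullet+\ell_\circ$. Let $\fB_r$ be its alteration pulled back from $\fN'$.

At a point of $V(\ell'_\bullet,\ell'_\circ)\subseteq\fB_r$, both $\ell'_\bullet$ and $\ell'_\circ$ are nonzero in $\gh$. For a general tropical point there, the common endpoint of the two legs is interior to the subsegment with sector $-r$, and it cuts this subsegment into pieces of lengths $\ell'_\bullet$ and $\ell'_\circ$. So near $V(\ell'_\bullet,\ell'_\circ)$ we have
\begin{equation}\label{eq:node}
\ell'_\bullet+\ell'_\circ=\delta_r,\qquad\ell_\bullet=d_r+\ell'_\bullet .
\end{equation}

Conversely, work near $V(\delta_r)\subseteq\fN'$. Any decomposition $\delta_r=\ell_\bullet'+\ell'_\circ$ with an isomorphism $\OO(\ell'_\bullet)\cong T_\bullet(-d_r)$ defines a point of $\fB_r$, by \eqref{eq:node} and $\ell_\circ=\delta-\ell_\bullet$. Condition (b) holds because the endpoint lies on the subsegment. Condition (c) holds because each end of the subsegment is a vertex or a point where one of the relevant $y_\rho$ vanishes.

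Thus, near $V(\ell'_\bullet,\ell'_\circ)$, the stack $\fB_r$ is the hypersurface $tt'=\delta_r$ in a sum of two line bundles over $\fN'$. The fiber coordinates $t,t'$ are the sections of $\ell'_\bullet,\ell'_\circ$. The refined intersection of this hypersurface with the zero section is the divisor of $\delta_r$. Therefore
\[
V(\ell'_\bullet,\ell'_\circ)=V(\delta_r),\qquad0^!_{\bullet,\circ}[\fB_r]=[V(\delta_r)],\qquad\OO(\ell'_\bullet-\ell_\bullet)=\OO(-d_r)\text{ on }V(\delta_r).
\]

\textbf{Step 4: Obstruction theories.}
Work over the locus in $\fB_r$ where the sections of all the $\ell'$ vanish. The map $C\to\sA$ of the glued curve restricts on each $C_k$, $k=1,2$, to the map of Construction~\ref{con:moduli}. Indeed, the line bundles agree, and the sections agree away from the markings, a schematically dense open. At the node, $\OO_C(\varphi)$ is glued by the identifications of both fibers with $\OO(\bar y)$, since the smoothing parameter is $\ell_\bullet+\ell_\circ$.

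By \eqref{eq:lifts}, pulling back $\Delta_{Y_r/\sU_r}$ asks that the lifts of $C_1$ and $C_2$ to $X$ agree at the node. So the alteration of $N_r$ over $\fB_r$ is the pullback of $M$ to $V(\delta_r)$. The same description before altering defines $q_r$. It is proper by Lemma~\ref{lem:proper}, since $Z_r\cap Z_{-r}$ is proper.

The normalization triangle
\[
R\pi_*f^*T^\ell_X\to R\pi_{1*}f^*T^\ell_X\oplus R\pi_{2*}f^*T_X^\ell\to f^*T^\ell_X|_{x_\bullet}\to
\]
is the usual compatibility datum \cite{Beh}, and it gives $c^!=\Delta^!_{Y_r/\sU_r}c_1^!c_2^!$. Apply $c^!$ and the Gysin map for the legs in $I$ to \eqref{eq:telescope}. Steps 1 and 3 turn the result into the stated formula.
\end{proof}

We also need to compare gluing of prestable and stable curves. The argument is that of \cite{Giv,Lee}. Suppose both sides are stable, and let
\[
\overline\gl:\overline\fD=\Ms_{g_1,I_1\cup\{\bullet\}}\times\Ms_{g_2,I_2\cup\{\circ\}}\to\Ms_{g,I}.
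\]
Write $\gl_{\beta_1}:\fD_{\beta_1}\to\fM$ for the maps above, and $\nu$ for the map $\fD_{\beta_1}\to\fM\times_{\Ms_{g,I}}\overline\fD$ and its base changes.

\begin{lemma}\label{lem:stab}
With insertions, $\overline\gl^![M]=\sum_{\beta_1}\nu_*\big(\OO(-\partial_\bullet)\cap\gl_{\beta_1}^![M]\big)$.
\end{lemma}

\begin{proof}
\'Etale locally, $\fM\times_{\Ms_{g,I}}\overline\fD$ is the divisor $V(\epsilon_1+\dots+\epsilon_k)$. Here the $\epsilon_i$ are the lengths of the successive edges over the distinguished edge of the stable curve. Each intermediate vertex, with the trees attached to it, has nonzero class. So the branches $V(\epsilon_i)$ belong to distinct closed substacks $\fD_{\beta_1}$, and the degree of $\beta_1$ orders them globally.

The sections of the $\epsilon_i$ are non-zero-divisors on $\fA$. Hence $\overline\gl^![\fA]$ is the class of the pullback of this divisor. Filter its structure sheaf by the ideals of the unions of the first several branches. The piece on the $i$th branch is twisted by $\OO(-\epsilon_1-\dots-\epsilon_{i-1})=\OO(-\partial_\bullet)$. Now apply $\theta$.
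\end{proof}

\section{The Log Quantum Ring}\label{s:ring}

All sectors in this section are standard.

\begin{lemma}\label{lem:forget}
Suppose $\beta\ne0$ or $2g-2+|I|>0$, and add a marking $*$ with sector zero. Then $M^+:=M_{g,I\cup\{*\},\beta}(s_I,0)$ is the universal curve $\pi:M^+\to M$. The maps $\ev_i$ for $i\in I$ are pulled back from $M$, and $[M^+]=\pi^*[M]$ with insertions.
\end{lemma}

\begin{proof}
On the universal curve $\fM^+\to\fM$ we have $T_i^+=T_i(-x_i)$. The natural maps $T_i^+\to T_i$ define $F:\fP^+\to\fP$. When a bubble containing $x_i$ and $*$ is contracted, $F$ adds the length of its edge to leg $i$. Locally $F$ is a product of smooth maps and maps $(t,t')\mapsto tt'$. So it is flat, integral and saturated.

A contracted component has class zero, so $\varphi$ is linear across it by (a). Conversely, a linear function that is $\ge0$ at both ends of an edge or leg is $\ge0$ in between. Thus $\fA^+=\fA\times_\fP\fP^+$, with the same endpoints $y_i$. This persists after altering $\fA$, and $[\fA^+]=F^*[\fA]$.

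The zero sections satisfy $F\circ0^+=0\circ\pi$, so $(0^+)^![\fA^+]=\pi^*0^![\fA]$. Finally, the map $C^+\to\sA$ and its lifts to $X$ factor through the contraction $C^+\to C$, which does not change $R\pi_*f^*T^\ell_X$.
\end{proof}

\begin{theorem}\label{thm:axioms}
The operations of Definition~\ref{def:Omega} satisfy (1)--(4) of Theorem~\ref{thm:A}.
\end{theorem}

\begin{proof}
\textbf{Splitting.}
Take $I_1=\{1,\dots,k\}$, so that $0\in I_2$. The class $\st^*\overline\gl_*(\xi_1\boxtimes\xi_2)\cap[M]$ is the pushforward of $(\xi_1\boxtimes\xi_2)\cap\overline\gl^![M]$. Apply Lemma~\ref{lem:stab} and Theorem~\ref{thm:gluing}. The left side of (1) becomes the sum, over $\beta_1$ and $r$, of the pushforwards along $\ev_0$ of
\[
\Big(\tau_\bullet\cdot\st^*\xi_1\prod_{i\le k}\ev_i^*a_i\Big)\cdot\Big(\tau_0\cdot\st^*\xi_2\prod_{i>k}\ev_i^*a_i\Big)\cap[N_r].
\]
Here $\tau_0=T_0\otimes\st^*T_0^{-1}$ is the same on the glued curve as on its second piece. Push forward first to the second factor of $N_r$. By \eqref{eq:basechange}, the first parenthesis is replaced by $\ev_\circ^*$ of the $r$-component of $\Omega_{g_1,k,\beta_1}(\xi_1;a_1,\dots,a_k)$. This gives the right side of (1).

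\textbf{Forgetting.}
By Lemma~\ref{lem:forget}, $M^+$ is the universal curve $C$ over $M$. Let $\rho:C\to\overline C$ be its stabilization, and let $\bar x_0$ be the image of the section $x_0$. Then $\tau_0^+=\tau_0\otimes\rho^*\OO(\bar x_0)\otimes\OO(-x_0)$.

We have $R\rho_*\OO_C=\OO_{\overline C}$, and hence $R\rho_*\OO(-x_0)=\OO(-\bar x_0)$, compatibly with base change. Both curves are flat over $M$. So $\rho_*(\tau_0^+\cap[M^+])$ is the flat pullback of $\tau_0\cap[M]$ to $\overline C$. The projection formula gives (2).

\textbf{Unit.}
For $\beta\ne0$, forget the marking carrying $1$. Since $\Ms_{0,3}$ is a point, $\tau_0^+=\pi^*T_0(-x_0)$. In genus zero, $R\pi_*\OO(-x_0)=0$. In homology, $\pi_*\pi^*=0$. So these terms vanish.

Let $\beta=0$ and $a\in\HH_s$. The curve is $\mathbb P^1$, with $x_1=0$ and $x_0=\infty$, and the $T_i$ are trivial. The third leg contributes a factor $\Aff^1$ to $\fA$ that plays no role, and we omit it. The endpoints are $y_1=\varphi(v)+\ell_1s$ and $y_0=\varphi(v)-\ell_0s$. The conditions defining $\fA$ say only that $y_{0j}\ge0$ when $s_j\ge0$ and that $y_{1j}\ge0$ when $s_j<0$. Taking these as coordinates gives $\fA=\sA\times\Aff^2$.

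The lifts $f$ are constant and unobstructed. So \eqref{eq:lifts} identifies $M$ with the fiber over $0\in\Aff^2$ of $W:=Y_s\times\Aff^2$, and $[M']=0^![W']$ for every alteration. The evaluation maps extend to log maps $e_0,e_1:W\to Y_s$ over $D_s$. In fiber coordinates $z_j$ on $Y_s$ and coordinates $t_0,t_1$ on $\Aff^2$, they are
\[
e_0(z,t)_j=(t_0t_1)^{\max(-s_j,0)}z_j,\qquad e_1(z,t)_j=(t_0t_1)^{\max(s_j,0)}z_j .
\]

Choose a fine alteration $Y'$ carrying $a$, and an alteration $W'$ on which both maps lift to $Y'$. We have $e_1^{-1}(Z_s)=Z_s\times\Aff^2$, and there $(e_0,\mathrm{pr}_{\Aff^2})$ is the identity. So there is a class
\[
(e_0,\mathrm{pr}_{\Aff^2})_*\big(e_1^*a\cap[W']\big)\in h_\circ(Z'_s\times\Aff^2).
\]
Its Gysin restriction to $t=(0,0)$ is $\Omega_{0,2,0}(1;a,1)$. The fiber of $W'$ over $t=(1,1)$ is an alteration of $Y'$ on which $e_0=e_1$. So the restriction to $(1,1)$ is $a$, by Theorem~\ref{thm:hironaka}. The two restrictions agree by homotopy invariance.

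\textbf{Duality.}
In cohomology, the projection formula gives
\[
(\Omega_{g,n,\beta}(\xi;a_1,\dots,a_n),a_0)=\int_{[M']}\st^*\xi\prod_{i=0}^n\ev_i^*a_i,
\]
which is symmetric.

Roots do not change rational cohomology, so every class in $\HH_s$ is defined on a smooth log blowup $b:Y'\to Y_s$. Let $\GG_m$ act on the fibers of $Y_s$ with weights $s$. The action lifts to $Y'$. The fixed locus in $Y_s$ is $D_s$, with attracting set $Z_s$ and repelling set $Z_{-s}$. Write $i_\pm:D_s\to Z_{\pm s}$ and $j_\pm:Z_{\pm s}\to Y_s$ for the inclusions.

Braden's theorem says that the natural map $i_-^*j_-^!F\to i_+^!j_+^*F$ is an isomorphism for every equivariant constructible complex $F$ \cite[Theorem 1]{Bra}. Take $F=Rb_*\QQ$ and pass to cohomology. Since $\GG_m$ contracts $Z_{\pm s}$ onto $D_s$, we find that restriction
\[
H^*_{Z'_{-s}}(Y')\longrightarrow H^*_c(Z'_s)
\]
is an isomorphism. The target is dual to $H^{BM}_*(Z'_s)=H^*_{Z_s'}(Y')$. So the pairing is perfect on each such $Y'$. Pullback to a finer alteration preserves it, so it is nondegenerate on the colimit.
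\end{proof}

\section{Invariance under Log Blowups}\label{s:invariance}

We first show that curves in $X$ with $\Sigma$-sectors compute the operations of $X_\Sigma$. The argument extends that of Abramovich and Wise \cite{AW} to our legs; compare also \cite{HHS}.

\begin{proposition}\label{prop:AW}
For $a_i\in\HH(X_\Sigma)$,
\[
\Omega^\Sigma_{g,n,\beta}(\xi;a_1,\dots,a_n)=\sum_{p_*\beta'=\beta}\Omega^{X_\Sigma}_{g,n,\beta'}(\xi;a_1,\dots,a_n).
\]
\end{proposition}

\begin{proof}
Fix $\Sigma$-sectors $s_i$ for all $i\in I$, and let $M\to\fA$ be the resulting model for $X$. Let $M^\sharp\to\fA^\sharp$ be the union, over $\beta'$ with $p_*\beta'=\beta$, of the models for $X_\Sigma$ in which the $s_i$ are standard sectors. The sectors fix the numbers $D_\rho\cdot\beta'$. Together with $\beta$ these fix the degree of $\beta'$ against an ample class, so the union is finite.

Let $\fB$ parametrize an object of $\fA$ with a subdivision of the edges and legs of its tropical curve such that:
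\begin{itemize}
\item each piece maps into a cone of $\Sigma$, so the $\Sigma$-coordinates $\varphi^\sharp$ of $\varphi$ are linear on it;
\item the last piece of leg $i$ has length $\ell_i'$ and is assigned the slope $s_i$;
\item the slope of $\sum w_\rho\varphi^\sharp_\rho$ strictly increases at each new vertex.
\end{itemize}
The subdivision defines a curve $C^\sharp\to C$ with inserted rational chains. Its tangent line at $x_i$ is $T_i(\ell'_i-\ell_i)=\OO(\ell_i')$.

\textbf{Claim:} $\fB\to\fA$ is an alteration over a neighborhood of $\fA^0$.

Take the neighborhood consisting of the cones on which no $\ell'_i$ is identically zero, together with their faces. The stack $\fB$ is described over $\fA$ by cones, one for each combinatorial type. It suffices to see that every tropical point has exactly one subdivision as above.

By Lemma~\ref{lem:lines}, the new vertices must be exactly the points where the sector changes, and these do satisfy the conditions. If $\ell_i'=0<\ell_i$, one must also put a vertex at the end of leg $i$. Such a tropical point is a limit of points with $\ell_i'>0$. So the incoming sector precedes $s_i$, and the slope of $w$ increases there too. This proves the claim.

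Now consider a point of $M^\sharp$, and push its labels forward to $X$. Suppose a rational component has class zero in $X$ and only one special point. The induced map $\varphi$ to $\RR^m$ has slope zero on its edge, so $\varphi^\sharp$ does too. The component then has degree zero against the relatively ample divisor $\sum w_\rho D_\rho$. So it has class zero in $X_\Sigma$, contradicting stability.

The components that become unstable are therefore bivalent. The map $\varphi$ is linear across them, and the slope of $w$ increases by their degree against $\sum w_\rho D_\rho$, which is positive. Contract them, adding their edge lengths together or to the legs.

Condition (c) holds, with $\ell'_i$ the original leg length. This is clear if the last vertex of the leg survives. If it is contracted, the sector changes there. By Lemma~\ref{lem:lines}, one of its coordinates $y_{i,\rho}-s_{i,\rho}\ell_i'$ with $s_{i,\rho}\ne0$ is zero, and this forces $s_{i,\rho}>0$.

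We obtain a map to $\fB$ from a neighborhood of the image of $M^\sharp$ in $\fA^\sharp$. It is strict and \'etale, since it only changes the labels on $(C^\sharp,\ell',\varphi^\sharp)$.

Over $V(\ell_i':i\in I)$, the composites $C^\sharp\to\sA_\Sigma\to\sA$ and $C^\sharp\to C\to\sA$ agree: the line bundles are the same, and the sections agree away from the markings. Lifts of $C^\sharp$ to $X_\Sigma=X\times_\sA\sA_\Sigma$ whose new components have class zero in $X$ are thus the same as lifts of $C$ to $X$. They are stable because the new components have positive degree against $\sum w_\rho D_\rho$. Hence $M^\sharp=M\times_\fA\fB$.

The obstruction theories agree, since $T^\ell_{X_\Sigma}=p^*T^\ell_X$ and $C^\sharp\to C$ contracts rational chains. The sections $\ell'_i$, the maps $\ev_i$ and $\st$, and the twist $\tau_0=\OO(\ell_0')\otimes\st^*T_0^{-1}$ agree as well. The claim and Theorem~\ref{thm:hironaka} finish the proof.
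\end{proof}

For any two subdivisions, define
\[
\Phi_{\Sigma_2\Sigma_1}:\HH(X_{\Sigma_1})\to\HH(X_{\Sigma_2}),\qquad a\mapsto\Omega^{\Sigma_2}_{0,2,0}(1;a,1).
\]
This involves only constant maps to $X$. Proposition~\ref{prop:AW} and the unit axiom for $X_\Sigma$ give
\begin{equation}\label{eq:id}
\Phi_{\Sigma\Sigma}=\mathrm{id}.
\end{equation}

\begin{lemma}\label{lem:bubble}
Let the inputs have arbitrary sectors, with $a_1\in\HH(X_{\Sigma_1})$ in the first formula. Then
\begin{align*}
\Omega^\Sigma_{g,n,\beta}(\xi;\Phi_{\Sigma_2\Sigma_1}a_1,a_2,\dots,a_n)&=\Omega^\Sigma_{g,n,\beta}(\xi;a_1,a_2,\dots,a_n),\\
\Phi_{\Sigma_2\Sigma_1}\Omega^{\Sigma_1}_{g,n,\beta}(\xi;a_1,\dots,a_n)&=\Omega^{\Sigma_2}_{g,n,\beta}(\xi;a_1,\dots,a_n).
\end{align*}
\end{lemma}

\begin{proof}
Add a marking $*$ with sector zero and insertion $1$.

For the first formula, use the gluing map from
\[
\fD=\fM_{0,\{1,*,\bullet\},0}\times\fM_{g,\{0,\circ,2,\dots,n\},\beta}.
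\]
Cap $\gl^![M]$ with the $\ev_i^*a_i$, and with $\st^*\xi$ and $\tau_0$ formed using the stabilization of the second factor. Push forward along $\ev_0$ and sum over output sectors. We compute the result twice, using Theorem~\ref{thm:gluing} and \eqref{eq:basechange}.

On the first factor $\partial_\bullet=0$, so the twist in the gluing theorem is $\tau_\bullet$. Cutting the node with $\Sigma_2$-sectors gives the left side of the formula. Cutting it with $\Sigma_1$-sectors gives the same expression with $\Phi_{\Sigma_1\Sigma_1}a_1$ as first input. By \eqref{eq:id}, this is the right side.

For the second formula, give leg $0$ a $\Sigma_2$-sector and use
\[
\fD=\fM_{g,\{\bullet,1,\dots,n\},\beta}\times\fM_{0,\{0,\circ,*\},0}.
\]
Cap $\gl^![M]$ with the $\ev_i^*a_i$, with $\st^*\xi$ and $\OO(-\partial_\bullet)$ from the first factor, and with $\OO(\ell_0'-\ell_0)$. Cutting with $\Sigma_1$-sectors gives $\Phi_{\Sigma_2\Sigma_1}\Omega^{\Sigma_1}$. Cutting with $\Sigma_2$-sectors gives $\Phi_{\Sigma_2\Sigma_2}\Omega^{\Sigma_2}=\Omega^{\Sigma_2}$.
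\end{proof}

\begin{theorem}[``Birational invariance'']\label{thm:invariance}
Let $\Sigma_0$ be the trivial subdivision. The map $\Phi:=\Phi_{\Sigma\Sigma_0}$ has the properties stated in Theorem~\ref{thm:B}.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:bubble}, applied to $\Omega_{0,2,0}$, gives $\Phi_{\Sigma_3\Sigma_2}\Phi_{\Sigma_2\Sigma_1}=\Phi_{\Sigma_3\Sigma_1}$. With \eqref{eq:id}, this shows that $\Phi$ is invertible. Applying the lemma to the output and to each input gives
\[
\Phi\,\Omega_{g,n,\beta}(\xi;a_1,\dots,a_n)=\Omega^\Sigma_{g,n,\beta}(\xi;\Phi a_1,\dots,\Phi a_n),
\]
and Proposition~\ref{prop:AW} identifies the right side.

The map $\Phi$ sends $\HH_s$ to the sum of the $\HH_r$ with $\bar r=s$. Only $r=0$ has $\bar r=0$, and on this sector $\Phi$ is the identity by the unit axiom. In particular $\Phi(1)=1$. In cohomology, (3) and (4) give $(a,b)=(a*1,b)=(a*b,1)$. This is the integral of the component of $a*b$ in $\HH_0$, so $\Phi$ preserves it.
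\end{proof}

\section{Toric Varieties and Mirror Algebras}

One motivation for the product formula of \cite{CHL} is the computation of the log theory of toric varieties. The ring can be found directly from Corollary~\ref{cor:ring}.

\begin{proposition}\label{prop:toric}
Let $X$ be a smooth projective toric variety with its full boundary and cocharacter lattice $N$. The product can be specialized to $Q=1$, and the resulting ring is isomorphic to the group ring $\HH_0[N]$. Here $\HH_0=\colim h^\circ(X')$ has its ordinary product.
\end{proposition}

\begin{proof}
Let $n_j\in N$ generate the rays, and give $\HH_s$ the weight $\sum s_jn_j$. Since $\sum(D_j\cdot\beta)n_j=0$, the product adds weights. If $\HH_s\ne0$, the support of $s$ spans a cone. So each weight contains finitely many sectors, and weight zero contains only $s=0$.

The input and output sectors determine $\beta$, so we may set $Q=1$. In weight zero only $\beta=0$ contributes. There $M=X$, and the product is the ordinary one.

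For $0\ne v\in N$, let $\vartheta_v$ be the class $1$ in the unique nonzero $\HH_s$ with $s\ge0$ of weight $v$. By Remark~\ref{rmk:compare}, $\vartheta_v*\vartheta_{-v}$ is computed on the stack of genus zero log stable maps with contact orders $v,-v,0$. This stack is log smooth, because $T^\ell_X$ is trivial. Its interior consists of the maps $t\mapsto x\cdot t^v$ with $x_0$ at $t=1$. So $\ev_0$ is proper and birational.

Suppose a node cuts off a subcurve whose only marking is $x_0$. The tropical map to $N_\RR$ is balanced, so it is constant on this tree. The subcurve then has class zero and is unstable. Hence $\partial_0=0$, and Theorem~\ref{thm:hironaka} gives $\vartheta_v*\vartheta_{-v}=1$.

The ring is thus $N$-graded with a central unit in each weight. Choosing these units on a basis of $N$ identifies it with $\HH_0[N]$.
\end{proof}

Finally, consider cohomology for an arbitrary pair. The three-pointed genus zero models have virtual dimension $\dim X-(K_X+D)\cdot\beta$. So $\Omega_{0,2,\beta}$ adds $2(K_X+D)\cdot\beta$ to the sum of the cohomological degrees of its inputs.

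The degree-zero part $\HH^0$ of the state space has a basis indexed by a vector $s\ge0$ and a connected component of $D_s$. These are the integral points of the dual cone complex of $D$. The degree formula gives:

\begin{corollary}
If $-(K_X+D)$ is nef, $\HH^0[[Q]]$ is a subring of the log quantum cohomology. If $K_X+D$ is nef, it is the quotient by the ideal of classes of positive degree. In the latter case this ideal is nilpotent, since all degrees are at most $2\dim X$.
\end{corollary}

\begin{remark}
A structure constant of $\HH^0[[Q]]$ is the virtual degree of the fiber of $\ev_0$ over a general point of a component of $Y_r$. On this fiber $\varphi(v_0)=\ell_0r$, which is the point constraint used to define the mirror algebra in \cite{GS19}. We do not carry out the formal comparison of the two definitions. In the present construction the nefness hypothesis serves only to separate degree zero from the rest of the ring, which is associative for every pair.
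\end{remark}

\end{document}
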